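\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\ff}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\aaa}{{\mathcal A}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\miss}{\operatorname{miss}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{Counting families with no large matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Erd\H os Matching Conjecture predicts the largest size of a family of $k$-subsets of $\{1,\ldots,n\}$ with no $s+1$ pairwise disjoint members. We count these families. We find their number asymptotically, and show that almost all of them lie in one of the two conjectured extremal examples, in three cases: for fixed $k\ge3$ and all $n$ and $s$; for all $k\ge 3$ when $s\to\infty$ and $n\ge(1+\eps)sk$; and for all $k\ge3$, $s\ge2$ when $n\ge\frac32(s+1)k$. For $s\ge2$ such a result was known for $n\ge2(s+1)k+38(s+1)^4$.
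\end{abstract}
MSC classification: 05D05, 05A16

\section{Introduction}

A \emph{matching} in a family $\ff$ is a collection of pairwise disjoint members, and $\nu(\ff)$ is the size of the largest one. Let $M(n,k,s)$ be the number of families $\ff\subset\binom{[n]}k$ with $\nu(\ff)\le s$. We assume $n\ge k(s+1)$, since otherwise every family is counted.

For $s=1$ we are counting intersecting families. By the Erd\H os--Ko--Rado theorem, the sets through a fixed point form a largest one. Balogh, Das, Delcourt, Liu and Sharifzadeh \cite{BDD} showed that for $n\ge3k+8\log k$ almost all intersecting families have a common point. The factor $3$ was then lowered to the optimal $2$ in \cite{FK18} and, with a larger second-order term, in \cite{BDL}.

\begin{thm}[Frankl, Kupavskii \cite{FK18}]
If $k\to\infty$ and $n\ge2k+2+2\sqrt{k\log k}$, then $M(n,k,1)=(n+o(1))2^{\binom{n-1}{k-1}}$.
\end{thm}

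Balogh, Garcia, Li and Wagner \cite{BGLW} relaxed the condition to $n\ge2k+100\log k$, and Yang \cite{Y} to $n\ge2k+3$. Li \cite{Li} settled $n=2k+2$ and $n=2k+1$. Our subject is the case $s\ge2$.

Here two examples compete. Put $r:=k(s+1)-1$. For an $s$-set $S$, the \emph{cover family} $\aaa(S)$ consists of all $k$-sets meeting $S$. For an $r$-set $Q$, we call $\binom Qk$ a \emph{clique}. Their sizes are
$$h=h(n,s):=\binom nk-\binom{n-s}k\qquad\text{and}\qquad\kappa:=\binom rk.$$
A family is \emph{trivial} if it lies in a cover family. Erd\H os \cite{E} conjectured that $\nu(\ff)\le s$ implies $|\ff|\le\max\{h,\kappa\}$. Frankl \cite{F13} proved this for $n\ge(2s+1)k-s$, and Frankl and Kupavskii \cite{FK22} for $n\ge\frac53sk-\frac23s$ and large $s$. For fixed $k$ and large $s$, Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)s$, and the remaining range was settled soon after.\footnote{A proof for all parameters is claimed in \cite{Mi}. The later paper \cite{CSW} treats the general conjecture as open, and we do not use \cite{Mi}.}

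\begin{thm}[Chi, Sun, Wang \cite{CSW}]\label{csw}
Fix $k\ge3$ and let $s\to\infty$. If $\ff\subset\binom{[n]}k$ and $\nu(\ff)\le s$, then $|\ff|\le\max\{h,\kappa\}$. If moreover $n=O(s)$ and $|\ff|\ge\max\{h,\kappa\}-o(n^k)$, then $\ff$ differs in $o(n^k)$ sets from a cover family or a clique.
\end{thm}

Much less was known about the number of families.

\begin{thm}[Balogh, Das, Liu, Sharifzadeh, Tran \cite{BDL}]
If $k\ge3$, $n\ge2(s+1)k+38(s+1)^4$ and $n\to\infty$, then $M(n,k,s)=\big(\binom ns+o(1)\big)2^h$.
\end{thm}

Our main result is the following counting version of the conjecture of Erd\H os.

\begin{thm}\label{main}
Fix $\eps>0$. Let $k\ge3$, $s\ge2$, $n\ge k(s+1)$ and $n\to\infty$, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] $k$ is bounded;
\item[(b)] $s\to\infty$ and $n\ge(1+\eps)sk$;
\item[(c)] $n\ge\frac32(s+1)k$.
\end{itemize}
Then
\begin{equation}\label{eqmain}
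M(n,k,s)=(1+o(1))\left[\binom ns2^h+\binom nr2^\kappa\right],
\end{equation}
and almost every family with $\nu(\ff)\le s$ lies in a cover family or in a clique.
\end{thm}

Part (a) solves the problem for each fixed $k\ge3$, including the transition from cliques to cover families. Part (b) places no restriction on $k$, and the coefficient of $sk$ in it is optimal. We leave open the case $k\to\infty$, $n=(1+o(1))sk$, and the case of bounded $s$ with $k\to\infty$ and $n<\frac32(s+1)k$.

For growing $k$, the extremal results quoted above do not cover (b) and (c), so we have to bound the size of the families as well as their number. Put $g:=\binom{n-s-k}{k-1}$.

\begin{thm}\label{large}
For $0<\eps\le\frac1{20}$ there are $c>0$, $k_0$ and $s_0$ with the following property. Let $k\ge k_0$ and $n\ge(1+\eps)(s+2)k$, and let either $s\ge s_0$ or $n\ge\frac32(s+1)k$. Then each non-trivial $\ff\subset\binom{[n]}k$ with $\nu(\ff)\le s$ has at most $h-cg$ members, and there are at most $2^{h-cg}$ such families.
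\end{thm}

The order of the term $g$ is right: the union of $s-1$ full stars and a Hilton--Milner family on the remaining points has $h-g+1$ members.

For bounded $s$ the proof rests on an inequality for the biased measure $\mu_p$ on $2^{[m]}$, under which each element is present independently with probability $p$. Families $\ff_0,\ldots,\ff_s$ are \emph{cross-dependent} if there are no pairwise disjoint $F_0\in\ff_0,\ldots,F_s\in\ff_s$. An \emph{upset} is a family closed under taking supersets.

\begin{thm}\label{cd}
Let $p=1-2^{-1/s}$. If the upsets $\ff_0,\ldots,\ff_s\subset2^{[m]}$ are cross-dependent, then $\mu_p(\ff_i)\le\frac12$ for some $i$.
\end{thm}

Equality holds when each $\ff_i$ consists of all sets meeting $[s]$.

Section~\ref{s2} contains the proof of Theorem~\ref{cd} and a companion for large $s$. In Section~\ref{s3} we transfer both to shifted uniform families. Theorem~\ref{large} and the case $k\to\infty$ of Theorem~\ref{main} are proved in Section~\ref{s4}, and bounded $k$ is treated in Section~\ref{s5}. Throughout, $q:=s+1$ and $N:=\binom nk$.

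\section{Cross-dependent families}\label{s2}

To prove Theorem~\ref{cd} we hand out the elements one at a time, keeping an invariant. The scheme is a discrete relative of Borell's proof of the Ehrhard inequality \cite{Bor}, and the weights $w_i$ below come from Zermelo's model of paired comparisons \cite{Z}.

\begin{proof}[Proof of Theorem~\ref{cd}]
Put $b_i:=1-\mu_p(\ff_i)$. A \emph{certificate} is a system of positive numbers $x_{ij}$, $i\ne j$, such that
$$x_{ij}+x_{ji}\le1\quad\text{for all }i\ne j,\qquad b_i^s<\prod_{j\ne i}x_{ij}\quad\text{for all }i.$$
If all $b_i<\frac12$, then $x_{ij}=\frac12$ is a certificate. We show by induction on $m$ that upsets with a certificate are not cross-dependent. For $m=0$ the inequality $b_i<1$ means $\emptyset\in\ff_i$, and we are done.

Let $m\ge1$. Consider the positive systems $y$ with $y_{ij}+y_{ji}=1$ and $\prod_jy_{ij}\ge\prod_jx_{ij}$ for all $i$. They form a non-empty compact set. Choose one with the largest product of all entries. Suppose that $y_{ij}y_{jl}y_{li}<y_{ji}y_{lj}y_{il}$ for some distinct $i,j,l$. Then there are $d_1,d_2,d_3>0$ with
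$$\frac{d_1}{y_{ij}}>\frac{d_3}{y_{il}},\qquad\frac{d_2}{y_{jl}}>\frac{d_1}{y_{ji}},\qquad\frac{d_3}{y_{li}}>\frac{d_2}{y_{lj}}.$$
Add a small multiple of $(d_1,d_2,d_3)$ to $(y_{ij},y_{jl},y_{li})$ and subtract it from $(y_{ji},y_{lj},y_{il})$. The products in rows $i,j,l$ all increase, a contradiction. So $y_{ij}y_{jl}y_{li}=y_{ji}y_{lj}y_{il}$ for all triples, which means that $y_{ij}=w_i/(w_i+w_j)$ for some positive $w_0,\ldots,w_s$.

Let $b_i^1$ and $b_i^0$ be the probabilities of missing $\ff_i$, given that the element $m$ is present or absent, respectively. Write $b_i^1=(1-\theta_i)b_i$ with $\theta_i\in[0,1]$. Since $p/(1-p)=2^{1/s}-1$, concavity gives
$$b_i^0=\big(1+(2^{1/s}-1)\theta_i\big)b_i\le(1+\theta_i)^{1/s}b_i.$$
Put $\theta_i':=(1-\tau)\theta_i<1$, where $\tau>0$ is so small that $(1+\theta_i)b_i^s<(1+\theta_i')\prod_ly_{il}$ for all $i$.

Give the element $m$ to an index $j$ maximizing $w_j\theta_j'$. That is, replace $\ff_j$ by $\{F\subset[m-1]:F\cup\{m\}\in\ff_j\}$, and every other $\ff_i$ by $\ff_i\cap2^{[m-1]}$. For each $i\ne j$, replace $y_{ji}$ by $(1-\theta_j')y_{ji}$ and $y_{ij}$ by $(1+\theta_i')y_{ij}$. The sum of these two entries is
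$$1+\frac{w_i\theta_i'-w_j\theta_j'}{w_i+w_j}\le1.$$
The product in row $j$ is multiplied by $(1-\theta_j')^s$, so it exceeds $(b_j^1)^s$. The product in row $i\ne j$ is multiplied by $1+\theta_i'$, so it exceeds $(b_i^0)^s$. The new upsets thus have a certificate, and the induction hypothesis applies.
\end{proof}

A family is \emph{shifted} if replacing an element of a member by a smaller element outside that member always gives a member. The next observation is well known.

\begin{lem}\label{pack}
Let $\ff$ be shifted, and let $F_0,\ldots,F_s\in\ff$ satisfy $\sum_i|F_i\cap[y]|\le y$ for every $y$. Then there are pairwise disjoint $F_0',\ldots,F_s'\in\ff$ with $|F_i'|=|F_i|$.
\end{lem}

\begin{proof}
List the elements of the $F_i$, with multiplicity, as $z_1\le z_2\le\ldots$. Then $z_l\ge l$. Replace $z_l$ by $l$ for every $l$.
\end{proof}

For large $s$ we use Feige's conjecture, which is now a theorem. Its link with fractional matchings goes back to \cite{AFH}.

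\begin{thm}[Fu et al.\ \cite{Fu}, Nie, Wei \cite{NW}]\label{feige}
If $X$ is a finite sum of independent non-negative random variables, each of mean at most $1$, then $\Pr[X<\E X+1]\ge1/e$.
\end{thm}

\begin{lem}\label{frac}
Fix an integer $C\ge 1$ and $\gamma\in(0,1)$, and let $s$ be sufficiently large. Let $\J\subset2^{[Cq]}$ be a shifted upset whose minimal members have size at most $C$, and suppose that $q$ copies of $\J$ are cross-dependent. Then $1-\mu_p(\J)\ge1/e$ for $p=(1-\gamma)/q$.
\end{lem}

\begin{proof}
Put $y_0:=\lfloor\gamma q/4\rfloor$, and let $\J_0$ consist of the members of size at most $C$ that avoid $[y_0]$. Suppose that $\J_0$ has a fractional matching of weight $(1+\gamma/4)q$. Normalize it to a distribution and draw $q$ independent sets $A_i$. For $y>y_0$ the mean of $\sum_i|A_i\cap[y]|$ is at most $y/(1+\gamma/4)\le y-\gamma^2q/20$. By Hoeffding's inequality this sum exceeds $y$ with probability exponentially small in $q$. Hence some outcome satisfies the condition of Lemma~\ref{pack}, a contradiction.

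By duality, $\J_0$ has a fractional cover $w$ with values in $[0,1]$ and weight at most $(1+\gamma/4)q$. Set $w:=1$ on $[y_0]$. Now the total weight $W$ is at most $(1+\gamma/2)q$, and $w(A)\ge1$ for all $A\in\J$. For $A\sim\mu_p$, Theorem~\ref{feige} applied to $w(A)/p$ gives $\Pr[w(A)<p(W+1)]\ge1/e$. Finally, $p(W+1)\le1$ for large $q$.
\end{proof}

\section{Shifted families}\label{s3}

Fix $0<\eps\le\frac1{20}$. We call $(n,k,s)$ \emph{admissible} if
$$k\ge k_0,\qquad n\ge(1+\eps)(s+2)k,\qquad\text{and either }\ n\ge\tfrac32qk\ \text{ or }\ s\ge s_1,$$
where $k_0$ and $s_1$ are sufficiently large in terms of $\eps$. Put $\aaa:=\aaa([s])$. The aim of this section is the following stability result.

\begin{thm}\label{shifted}
There is $c=c(\eps)>0$ such that, for admissible $(n,k,s)$, each shifted $\ff\subset\binom{[n]}k$ with $\nu(\ff)\le s$ satisfies $h-|\ff|\ge c|\aaa\setminus\ff|$.
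\end{thm}

We begin with a rough version. It uses a junta approximation in the manner of \cite{FK20}, and then compares two biases, as in \cite{EKL}.

\begin{lem}\label{rough}
For each $\eta\in(0,1)$ there is $\delta>0$ such that the following holds when $k_0,s_1$ are large enough in terms of $\eps,\eta$. Let $(n,k,s)$ be admissible with $n\le4qk$, and let $\ff$ be shifted with $\nu(\ff)\le s$ and $|\ff|\ge h-\delta N$. Then $|\aaa\setminus\ff|\le4\eta N$.
\end{lem}

\begin{proof}
For an integer $C$ put $\delta:=\sum_{j>C}e^{-\eps^2j/8}$. Choose $C$ so large that $C\delta$ is sufficiently small in terms of $\eps$ and $\eta$. All implied constants in this proof are absolute. Put $m:=Cq$ and $p:=k/n$. Let $p_0:=1-2^{-1/s}$ if $n\ge\frac32qk$, and $p_0:=(1-\delta/2)/q$ otherwise. As $\ln2/q\le1-2^{-1/s}\le1/q$, in both cases
$$\frac1{4q}\le p\le\Big(1-\frac\eps2\Big)p_0,\qquad p_0\le\frac1q.$$

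\textbf{The junta.} Call a $k$-set $F$ \emph{typical} if $|F\cap[y]|\le y/q$ for all $y\ge m$. Any other $k$-set has $|F\cap[qj]|\ge j$ for some $j>C$. By the Chernoff bound, at most $\delta N$ sets are not typical. Let $\J\subset2^{[m]}$ be the upset generated by the sets $F\cap[m]$ with $F\in\ff$ typical. It is shifted, and its generators have size at most $C$. Typical sets with pairwise disjoint traces on $[m]$ satisfy the condition of Lemma~\ref{pack}, so $q$ copies of $\J$ are cross-dependent. Theorem~\ref{cd} or Lemma~\ref{frac}, according to the choice of $p_0$, yields
\begin{equation}\label{e1}
1-\mu_{p_0}(\J)\ge(1-p_0)^s-\delta.
\end{equation}
The trace on $[m]$ of a uniformly random $k$-set is within $4m/n\le4C/k\le\delta$ of $\mu_p$ in total variation \cite{DF}. Since $h/N\ge1-(1-p)^s$, we obtain
\begin{equation}\label{e2}
1-\mu_p(\J)\le(1-p)^s+3\delta.
\end{equation}

\textbf{Comparing the biases.} Define $\rho$ by $1-p_0=(1-p)^\rho$. Then $1+\eps/2\le\rho\le8$. We claim that for $0\le y\le x\le1$
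\begin{equation}\label{two}
\big((1-p)x+py\big)^\rho\ge(1-p_0)x^\rho+p_0y^\rho+\tfrac\eps8\,p_0\,y^\rho(x-y).
\end{equation}
For $y=0$ this is an equality. For $y>0$ and $0\le z\le p$ we have $(1-p)x/y+z\ge(1-p+z)(1+\frac{x-y}2)$, so
$$\big((1-p)x+py\big)^\rho-(1-p_0)x^\rho=y^\rho\int_0^p\rho\Big(\frac{(1-p)x}y+z\Big)^{\rho-1}dz\ge p_0y^\rho\Big(1+\frac{x-y}2\Big)^{\rho-1}.$$
The last factor is at least $1+(\rho-1)(x-y)/4$, which proves \eqref{two}. By induction on the number of coordinates, \eqref{two} implies that $\mu_{p_0}(\mathcal D)\le\mu_p(\mathcal D)^\rho$ whenever $\mathcal D$ is the complement of an upset.

For $A\sim\mu_p$ let $x_j$ and $y_j$ be the probabilities that $A\notin\J$, given $A\cap[j]=\emptyset$ and $A\cap[j]=\{j\}$, respectively. Then $y_j\le x_j$ and $x_{j-1}=(1-p)x_j+py_j$. Define $x_j',y_j'$ in the same way for $\mu_{p_0}$, and put $\Delta_j:=x_j^\rho-x_j'\ge0$. From \eqref{two} and $y_j'\le y_j^\rho$ we get
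$$\Delta_{j-1}\ge(1-p_0)\Delta_j+\tfrac\eps8\,p_0\,y_j^\rho(x_j-y_j).$$
By \eqref{e1} and \eqref{e2}, $\Delta_0=O(\delta)$. Since $(1-p_0)^s\ge1/e$, it follows that
\begin{equation}\label{e3}
\frac1q\sum_{j=1}^sy_j^8(x_j-y_j)=O(\delta/\eps).
\end{equation}

Consider $j$ with $s-j+1\ge\eta q$. We have $x_{j-1}\ge x_0\ge x_0'\ge\frac13$. Also $(1-p)^{j-1}x_{j-1}\le x_0$, so \eqref{e2} gives $x_{j-1}\le(1-p)^{s-j+1}+3e\delta\le1-\eta/6$. The members of $\J$ that avoid $[j-1]$ form a shifted upset on $\{j,\ldots,m\}$. Its most influential coordinate is therefore $j$, with influence $x_j-y_j$. The Poincar\'e inequality now gives
$$\eta/18\le x_{j-1}(1-x_{j-1})\le pm(x_j-y_j)\le C(x_j-y_j).$$
By \eqref{e3}, the number of such $j$ with $y_j\ge\eta$ is $O(qC\delta/(\eps\eta^9))$, which is at most $\eta q$. At most $\eta q$ indices $j\le s$ were not considered. Thus
\begin{equation}\label{e4}
\Pr[A\cap[s]\ne\emptyset,\ A\notin\J]\le p\sum_{j\le s}y_j\le3\eta.
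\end{equation}

\textbf{Back to $\ff$.} Put $\J':=\{F\in\binom{[n]}k:F\cap[m]\in\J\}$. From $x_0^\rho\ge x_0'$ and \eqref{e1} we get $x_0\ge(1-p)^s-O(\delta)$. Hence $|\J'|\le h+O(\delta)N\le|\ff|+O(\delta)N$. As $|\ff\setminus\J'|\le\delta N$, this gives $|\J'\setminus\ff|=O(\delta)N$. By \eqref{e4}, $|\aaa\setminus\J'|\le(3\eta+\delta)N$, and the lemma follows.
\end{proof}

The exact step follows Frankl's argument \cite{F13}, with the second-moment idea of \cite{FK22}. We need three known facts. The first concerns the shadow $\partial\G$, the family of sets obtained by deleting one element from a member of $\G$.

\begin{thm}[Frankl \cite{F13}]\label{shadow}
If $\G$ is uniform and $\nu(\G)\le s$, then $|\G|\le s|\partial\G|$.
\end{thm}

The second is Lov\'asz's form of the Kruskal--Katona theorem \cite{L2}: a family of $\binom za$ sets of size $a$, with $z\ge a$ real, covers at least $\binom zb$ sets of each size $b\le a$. The third comes from the eigenvalues of the Kneser graph \cite{L1}: if $n'\ge2k'$, $\G\subset\binom{[n']}{k'}$ has density $\alpha$, and $E,E'$ is a random pair of disjoint $k'$-sets, then
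\begin{equation}\label{kneser}
\Pr[E,E'\in\G]\le\alpha^2+\frac{k'}{n'-k'}\,\alpha(1-\alpha).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{shifted}]
Put $n':=n-q$, $k':=k-1$ and $N':=\binom{n'}{k'}$. For $i\in[q]$ let $\ff_i:=\{F\setminus\{i\}:F\in\ff,\ F\cap[q]=\{i\}\}$, and let $\ff_0$ consist of the members of $\ff$ avoiding $[q]$. The families $\ff_1,\ldots,\ff_q$ are cross-dependent, and $\ff_1\supset\ldots\supset\ff_q\supset\partial\ff_0$ because $\ff$ is shifted. Put
$$\alpha:=|\ff_q|/N',\qquad\beta:=\sum_{i\le s}\big(1-|\ff_i|/N'\big).$$
By Theorem~\ref{shadow}, $|\ff\setminus\aaa|=|\ff_0|+|\ff_q|\le q\alpha N'$. Also $|\aaa\setminus\ff|\ge\beta N'$. Since $h-|\ff|=|\aaa\setminus\ff|-|\ff\setminus\aaa|$, it suffices to prove
\begin{equation}\label{goal}
\beta\ge(1+\eps/2)q\alpha.
\end{equation}

For an integer $t$ with $q\le t\le n'/k'$, choose $t$ pairwise disjoint $k'$-subsets of $[n]\setminus[q]$ at random. Let $X_i$ of them lie in $\ff_i$, and put $X:=X_q$ and $Y:=\sum_{i\le s}(t-X_i)$. Then $\E X=t\alpha$ and $\E Y=t\beta$. There is $u\in\{0,\ldots,s\}$ with $X_{q-u}\le u$, as otherwise we could greedily pick disjoint sets from $\ff_q,\ldots,\ff_1$. For this $u$,
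\begin{equation}\label{konig}
X\le u\le s,\qquad Y\ge u(t-u).
\end{equation}
In particular $Y\ge X(t-s)$, and so $\beta\ge(t-s)\alpha$. If $n\ge4qk$, then the choice $t=3q$ proves \eqref{goal}.

Now let $n\le4qk$ and $t:=\lceil(1+\eps)q\rceil\le n'/k'$. Let $\eta$ be sufficiently small in terms of $\eps$, and take $\delta$ from Lemma~\ref{rough}. If $|\ff|<h-\delta N$, then the theorem holds with $c\le\delta$. Otherwise $\beta N'\le4\eta N$. Since $N'\ge\frac kn(1-\frac{sk}n)N\ge\eps N/(8q)$, we get $\alpha\le\beta/(\eps q)\le32\eta/\eps^2$. So we may assume that $\alpha$ is as small as we wish in terms of $\eps$.

\textbf{The case $q\ge8/\eps^2$.} Here $t\le2s$, so $tX-X^2/\eps\le\eps t^2/4\le s(t-s)$. By \eqref{konig} and concavity,
$$Y\ge\min\{X(t-X),\,s(t-s)\}\ge tX-X^2/\eps.$$
By \eqref{kneser}, $\E X^2\le t\alpha(2+t\alpha)$. Hence $\beta\ge\alpha\big(t-(2+t\alpha)/\eps\big)$, which gives \eqref{goal} for $\alpha\le\eps^2/8$.

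\textbf{The case $q<8/\eps^2$.} We may assume $\alpha>0$. Let $\alpha^+$ be the density of the $2k'$-sets containing a member of $\ff_q$. As $n'\ge(s+2)k'$, we may choose at random one $2k'$-set and $s$ sets of size $k'$, all pairwise disjoint. Cross-dependence and the union bound give $\beta\ge\alpha^+$. Write $|\ff_q|=\binom{n'-d}{n'-k'}$ with $0\le d\le k'$, and apply Lov\'asz's theorem to the complements. We obtain
$$\alpha=\prod_{l=k'+1}^{n'}\Big(1-\frac dl\Big),\qquad\alpha^+\ge\prod_{l=2k'+1}^{n'}\Big(1-\frac dl\Big)\ge\alpha^{1-k'/(n'-k')}\ge\alpha^{1-1/(8q)},$$
where we used that the factors increase with $l$. For small $\alpha$ the right-hand side is at least $2q\alpha$.
\end{proof}

\section{Counting families of large sets}\label{s4}

We first prove the lower bound in \eqref{eqmain}, for all $k\ge3$. A uniformly random subfamily of $\aaa(S)$ leaves some point of $[n]$ uncovered with probability at most $n2^{-\binom{n-2}{k-2}}$. It lies in another cover family with probability at most $2^{n-\binom{n-s-1}{k-1}}$. Both bounds tend to $0$. If $r\to\infty$, then almost every subfamily of $\binom Qk$ has union exactly $Q$, which is a proper subset of $[n]$. If $r$ is bounded, then the second term of \eqref{eqmain} is negligible. So the families lying in a cover family or a clique are already as numerous as \eqref{eqmain} claims. It remains to show that the others are few.

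Write $\ff-S$ for the family of members of $\ff$ that avoid $S$. For $j\ge1$, call $\G$ \emph{$j$-resilient} if $\nu(\G)=j$ and $\nu(\G-\{v\})=j$ for every point $v$. Let $R(n,j)$ be the number of $j$-resilient families in $\binom{[n]}k$.

Let $\nu(\ff)\le s$. A \emph{splitting of order $j$} of $\ff$ is a set $S$ with $|S|=s-j$ and $\nu(\ff-S)\le j$. The empty set is a splitting, and every splitting lies in a maximal one. If a maximal splitting $S$ has order $0$, then $\ff$ is trivial. If it has order $j\ge1$, then $\ff-S$ is a $j$-resilient family on $n_j:=n-s+j$ points. We have $h=h(n,s-j)+h(n_j,j)$ and $\binom n{s-j}\le\binom ns$. So the number of families with a maximal splitting of order $j\ge1$ is at most
\begin{equation}\label{split}
\binom ns2^h\cdot R(n_j,j)\,2^{-h(n_j,j)}.
\end{equation}

\begin{lem}\label{small}
Let $k\ge3$ and $n\ge20k^3j$. Then each $j$-resilient family in $\binom{[n]}k$ has at most $h(n,j)/2$ members, and $R(n,j)\le2^{h(n,j)/2}$.
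\end{lem}

\begin{proof}
Let $W$ be the union of a matching of size $j$. For $v\in W$ let $W_v$ be the union of a matching of size $j$ that avoids $v$. Every member contains some $v\in W$ and meets $W_v$. At most $Z:=(jk)^2\binom{n-2}{k-2}$ sets have this property, and there are at most $n^{2(jk)^2}\le2^{2Z}$ choices for $W$ and the $W_v$. Finally, $h(n,j)\ge j\binom{n-j}{k-1}\ge\frac{jn}{2k}\binom{n-2}{k-2}\ge10Z$.
\end{proof}

We bound the number of maximal families by the set-pair method of \cite{BDD,BDL}.

\begin{lem}\label{maximal}
Put $B:=\binom{qk}k$. At most $\sum_{i\le B}\binom Ni$ families in $\binom{[n]}k$ are maximal subject to $\nu\le s$.
\end{lem}

\begin{proof}
Let $\ff$ be maximal. Choose an inclusion-minimal $\T\subset\ff$ such that $\nu(\T-G)\ge s$ for each $k$-set $G\notin\ff$. Then $\ff=\{G:\nu(\T-G)<s\}$, so $\T$ determines $\ff$. For each $E\in\T$ there is $G\notin\ff$ such that every matching of size $s$ in $\T-G$ uses $E$. Fix one such matching, and let $W_E$ be the union of $G$ and its $s-1$ other members. A member $E'\ne E$ of $\T$ avoiding $W_E$ could replace $E$ in this matching. Hence, for $E'\in\T$, we have $E'\cap W_E=\emptyset$ if and only if $E'=E$. As $|W_E|=sk$, Bollob\'as's inequality \cite{Bo} gives $|\T|\le B$.
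\end{proof}

Recall the $(i,j)$-shift for $i<j$. It replaces each member $F$ with $j\in F$, $i\notin F$ by $F\setminus\{j\}\cup\{i\}$, unless that set is already present. Shifts preserve size and do not increase $\nu$, and finitely many of them produce a shifted family \cite{F87}. They may destroy non-triviality and resilience, which the next two lemmas have to take into account. Stopping at the last non-trivial family is an idea of Frankl and F\"uredi \cite{FF}.

\begin{lem}\label{hm}
There is $c=c(\eps)>0$ such that, for admissible $(n,k,s)$, each non-trivial $\ff\subset\binom{[n]}k$ with $\nu(\ff)\le s$ has $|\ff|\le h-cg$.
\end{lem}

\begin{proof}
Keep the notation $n',k',N'$, and note that $g=\binom{n'-k'}{k'}$. Suppose first that shifting ends in a non-trivial family, which we again call $\ff$. Then there is some $E\in\ff_q$. Choose at random $s$ pairwise disjoint $k'$-sets $E_1,\ldots,E_s$ that avoid $E\cup[q]$. Each is uniform on $g$ sets, and always $E_i\notin\ff_i$ for some $i$. Thus $|\aaa\setminus\ff|\ge g$, and Theorem~\ref{shifted} applies.

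Otherwise we reach a non-trivial family $\G$ whose $(i,j)$-shift lies in some $\aaa(S)$. Then $i\in S$, $j\notin S$, and $T:=S\cup\{j\}$ meets every member of $\G$. For $u\in T$ put $\G_u:=\{G\setminus\{u\}:G\in\G,\ G\cap T=\{u\}\}$. These families are cross-dependent. The families $\G_i$ and $\G_j$ are non-empty because $\G$ is non-trivial, and they have no common member because the shift lies in $\aaa(S)$. Therefore
$$h-|\G|\ge Z:=N'-|\G_i\cup\G_j|+\sum_{u\in T\setminus\{i,j\}}(N'-|\G_u|).$$
From now on $i$ and $j$ play symmetric roles, so let $|\G_j|\le N'/2$. Since $n'\ge3k'$, by \eqref{kneser} there is $E\in\G_j$ such that at most $\frac34g$ members of $\G_j$ avoid $E$. Choose at random pairwise disjoint $k'$-sets $E_u$, $u\in T\setminus\{j\}$, that avoid $E\cup T$. Always $E_u\notin\G_u$ for some $u$, so the union bound gives $1\le\frac34+Z/g$. Thus $Z\ge g/4$.
\end{proof}

When $s$ is much larger than $k$, the gap $cg$ is too small to pay for the number of maximal families. In that range resilient families have a larger gap. We use the following fact.

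\begin{thm}[Huang, Loh, Sudakov \cite{HLS}]\label{hls}
If $n\ge tk$ and $\G_1,\ldots,\G_t\subset\binom{[n]}k$ are cross-dependent, then some $\G_i$ has density at most $(t-1)k/n$.
\end{thm}

\begin{lem}\label{gap}
Let $(n,k,s)$ be admissible with $k^{10}\le n\le20k^3s$. Then each $s$-resilient $\ff\subset\binom{[n]}k$ has $|\ff|\le h-N/k^6$.
\end{lem}

\begin{proof}
Asymptotic notation refers to $k\to\infty$ with $\eps$ fixed. Put $D:=\binom{n-1}{k-1}$ and $L:=sD/k^3$, so that $L\ge N/(20k^5)$ and $L\ge2D$. Define $\miss(\G):=\min_{|S|=s}|\aaa(S)\setminus\G|$. We claim that
\begin{equation}\label{claim}
\text{if }\nu(\G)\le s\text{ and }\miss(\G)\le L,\text{ then }\G\text{ is not $s$-resilient and }\miss(\G)\le2(h-|\G|).
\end{equation}

Let $S$ attain the minimum. The \emph{link} of $v\in S$ is the family of $(k-1)$-sets $E\subset[n]\setminus S$ with $E\cup\{v\}\in\G$. Let $S'$ consist of the points of $S$ whose link has density at least $1-\eps/4$, and put $j:=s-|S'|$. Since $\binom{n-s}{k-1}\ge\eps D/2$, we have $j\le8s/(\eps^2k^3)$.

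Suppose that $\G-S'$ contains a matching of size $j+1$, with union $W$. A random $(k-1)$-subset of $[n]\setminus S$ meets $W$ with probability $O((j+1)k^2/n)=o(1)$. So on the set $[n]\setminus(S\cup W)$, which has $(1-o(1))n$ points, the links of the points of $S'$ have density at least $1-\eps/3$. As $sk\le n/(1+\eps)$, Theorem~\ref{hls} shows that these restricted links are not cross-dependent. This gives a matching of size $s+1$ in $\G$, a contradiction.

Thus $S'$ is a splitting of order $j<s$, and $\G$ is not $s$-resilient. Extend $S'$ to a maximal splitting $S_1$, of order $l\le j\le n/(40k^3)$. Lemma~\ref{small} gives $|\G-S_1|\le h(n_l,l)/2$; for $l=0$ both sides vanish. So for any $s$-set $S_2\supset S_1$,
$$h-|\G|\ge|\aaa(S_1)\setminus\G|+\tfrac12h(n_l,l)\ge\tfrac12|\aaa(S_2)\setminus\G|.$$
This proves \eqref{claim}.

By \eqref{claim}, $\miss(\ff)>L$. Now shift $\ff$; each shift changes $\miss$ by at most $D$. If the final shifted family has $\miss>L$, then Theorem~\ref{shifted} gives $h-|\ff|\ge cL$. Otherwise the first family in the process with $\miss\le L$ has $\miss\ge L/2$, and \eqref{claim} gives $h-|\ff|\ge L/4$. Both bounds exceed $N/k^6$ for large $k$.
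\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
The bound on the size is Lemma~\ref{hm}. Next we show that there is $c'=c'(\eps)>0$ such that, for admissible triples,
\begin{equation}\label{res}
R(n,s)\le2^{h-c'g}.
\end{equation}
An $s$-resilient family is non-trivial, and so is contained in a maximal family with $\nu\le s$ that is again $s$-resilient and non-trivial. We distinguish three ranges.

\textbf{$n\ge20k^3s$.} Here \eqref{res} follows from Lemma~\ref{small}, since $h\ge g$.

\textbf{$n\le k^{10}$.} By Lemma~\ref{maximal} there are at most $(N+1)^B\le2^{k^2B}$ maximal families. Since $n-s-k\ge(1+\eps/2)qk$, we have
$$g\ge\frac1n\binom{n-s-k}k\ge k^{-10}(1+\eps/2)^kB.$$
So $k^2B=o(g)$, and \eqref{res} follows from Lemma~\ref{hm}.

\textbf{$k^{10}\le n\le20k^3s$.} We have $B/N\le(1+\eps)^{-k}$, so by Lemma~\ref{maximal} there are at most $2^{N/(2k^6)}$ maximal families. Lemma~\ref{gap} gives $R(n,s)\le2^{h-N/(2k^6)}$. This implies \eqref{res}, because $g\le kN/n\le N/k^9$.

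Take $s_0:=3s_1$. Under the assumptions of the theorem, all triples $(n_j,k,j)$ with $1\le j\le s$ are admissible. Indeed, the linear lower bounds on $n$ pass to $n_j$, and if $j<s_1$ and $s\ge s_0$, then $n_j\ge sk/2\ge\frac32(j+1)k$. These triples all have the same value of $g$. By \eqref{split} and \eqref{res}, the number of non-trivial families is at most $s\binom ns2^{h-c'g}$. As $g\ge n^2$ for large $k$, this is at most $2^{h-c'g/2}$.
\end{proof}

Theorem~\ref{main} for $k\to\infty$ follows. In case (b) apply Theorem~\ref{large} with $\min\{\eps/2,\frac1{20}\}$ in place of $\eps$. In case (c) apply it with $\eps=\frac1{20}$, noting that $\frac32(s+1)\ge\frac{21}{20}(s+2)$ for $s\ge2$.

\section{Counting families of sets of bounded size}\label{s5}

By passing to subsequences, it remains to prove Theorem~\ref{main} for fixed $k\ge3$. Put $m^*:=\max\{h,\kappa\}$. We call a class of families \emph{negligible} if its size is a $o(1)$ fraction of the right-hand side of \eqref{eqmain}.

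By \eqref{split} and Lemma~\ref{small}, the families with a maximal splitting of order $j$, where $1\le j\le n/(40k^3)$, form a negligible class. Hence
\begin{equation}\label{fewsplit}
\text{the non-trivial families with a splitting of order at most }n/(40k^3)\text{ are negligible.}
\end{equation}
This finishes the proof if $n\ge40k^3s$. So we assume that $s/n\to x\in(0,1/k]$. We need two more results. For $x=1/k$ the first one holds with constant weights.

\begin{thm}[Cao, Liu, Zhang {\cite[Lemma 3.2]{CLZ}}; see also \cite{CSW}]\label{clz}
In this setting, if $\nu(\ff)\le s$, then there is $w:[n]\to[0,1]$ of total weight at most $s+o(n)$ such that $w(F)\ge1$ for all but $o(n^k)$ members $F$ of $\ff$.
\end{thm}

Let $e(X_1,\ldots,X_k)$ be the number of tuples in $X_1\times\ldots\times X_k$ whose entries form a member of the family under consideration.

\begin{thm}[Lenz, Mubayi, Mycroft \cite{LMM}]\label{lmm}
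For all $k\ge3$ and $\alpha>0$ there is $\zeta_0>0$ such that the following holds for all large $u$ divisible by $k$. If a family in $\binom{[u]}k$ has all degrees at least $\alpha u^{k-1}$, and $e(X_1,\ldots,X_k)\ge\frac12\prod|X_i|-\zeta_0u^k$ for all $X_1,\ldots,X_k\subset[u]$, then it has a perfect matching.
\end{thm}

Choose constants $\delta\ll\zeta\ll\alpha\ll1/k$, each sufficiently small in terms of those to its right. Implied constants below depend only on $k$.

Round the weights of Theorem~\ref{clz} up to multiples of $1/n$. The family $\{F:w(F)\ge1\}$ has matching number $s+o(n)$ at most. Deleting the points of $o(n)$ members of a largest matching brings this number down to at most $s$, and removes $o(n^k)$ sets. We obtain at most $(n+1)^n$ families with $\nu\le s$ such that every $\ff$ lies in one of them, apart from $o(n^k)$ members. Apply Theorem~\ref{csw} to these families. It shows that, outside a negligible class, for every $\ff$ there is a cover family or clique $\K$ with
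$$|\ff\setminus\K|\le\delta n^k,\qquad|\K|\ge m^*-\delta n^k.$$
There are at most $2^{n+1}$ choices for $\K$, and $\delta\ll\zeta$. So we may also assume that $\ff\cap\K$ has any property that fails for at most a $2^{-\Omega(\zeta^2n^k)}$ fraction of the subfamilies of $\K$.

\medskip
\textbf{$\K=\aaa(S)$ is a cover family.} The density of $\K$ is at most $1-(1-1/k)^k+o(1)$, whereas $\kappa/N$ is close to $1$ when $r$ is close to $n$. Hence $n\ge qk+\sigma n$ for some $\sigma=\sigma(k)>0$. Call $v\in S$ \emph{good} if every $U\subset[n]\setminus\{v\}$ with $|U|\ge\sigma n$ contains a set $E$ with $E\cup\{v\}\in\ff$. If $\zeta n$ points of $S$ are not good, then $\ff$ omits $\Omega(\zeta n^k)$ members of $\K$ that can be specified in $2^{O(n^2)}$ ways. As $k\ge3$, we may assume that this does not happen.

Let $S'$ be the set of good points, and put $j:=s-|S'|\le\zeta n$. A matching of size $j+1$ in $\ff-S'$ could be extended greedily by one set through each point of $S'$, since at most $qk$ points are ever used or reserved. So $S'$ is a splitting of order $j$, and \eqref{fewsplit} applies.

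\medskip
\textbf{$\K=\binom Qk$ is a clique.} We have $(k+\frac12)^k-(k-\frac12)^k>k^k$ for $k\ge3$. Thus $h-\kappa=\Omega(n^k)$ when $n\ge(k+\frac12)s$, and so in the present case $n\le(1+\frac1{2k})r$. Put $D:=\binom r{k-1}$. Since $(1+\frac1{2k})^{k-1}<\sqrt e<1.65$, each point $y$ lies in at most $0.66D$ of the $k$-sets $F$ with $F\setminus\{y\}\not\subset Q$.

By Hoeffding's inequality and a union bound, we may assume that $\ff$ satisfies
\begin{equation}\label{dense}
e(X_1,\ldots,X_k)\ge\tfrac12\prod_i|X_i\cap Q|-\zeta n^k\quad\text{for all }X_1,\ldots,X_k\subset[n].
\end{equation}
Let $V$ be the set of points $v\in[n]$ that lie in at least $\alpha n^{k-1}$ members $F\in\ff$ with $F\setminus\{v\}\subset Q$. Then $|V\setminus Q|\le\delta n/\alpha$. Applying \eqref{dense} to $Q\setminus V,Q,\ldots,Q$ gives $|Q\setminus V|=O(\zeta n)$. Therefore, by Theorem~\ref{lmm}, whenever we delete $O(\zeta n)$ points from $V$, all but fewer than $k$ of the remaining points can be covered by a matching of $\ff$ inside them.

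In particular $|V|\le r$. Put $d:=r-|V|=O(\zeta n)$, and let $\X$ consist of the members of $\ff$ not contained in $V$. Then $\nu(\X)\le d$. Indeed, $d+1$ disjoint members of $\X$ together with $V$ span at least $qk$ points, so they would extend to a matching of size $q$. If $d=0$, then $\X=\emptyset$ and $\ff$ lies in a clique.

Let $d\ge1$. Let $W$ be the union of a largest matching in $\X$, so that $|W|\le kd$ and every member of $\X$ meets $W$. Let $Y$ be the set of points lying in at least $\alpha n^{k-1}$ members of $\X$. Since $k(d+1)<\alpha n$, a greedy choice shows that $|Y|\le d$. To specify $\X$, we specify its members through each point $y\in W$.

If $y\notin Y$, then there are at most $\alpha n^{k-1}$ such members. If $y\in Y$, then at most $\alpha n^{k-1}$ of them satisfy $F\setminus\{y\}\subset Q$. For $y\notin V$ this holds by the definition of $V$, and for $y\in V$ it holds because they all meet $Q\setminus V$. The other members through $y$ are chosen from at most $0.66D$ candidates. As $\alpha$ is small, at most $\alpha n^{k-1}$ sets through a given point can be chosen in at most $2^{D/(10k)}$ ways. So, given $Q,V,W,Y$, there are at most $2^{0.76dD}$ choices for $\X$.

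The rest of $\ff$ lies in $\binom Vk$, and $\binom{r-d}k\le\kappa-d\binom{r-d}{k-1}\le\kappa-0.9dD$. Hence the number of these families is at most
$$\sum_{d\ge1}2^{4n+\kappa-0.14dD}=o(2^\kappa),$$
because $D=\Omega(n^2)$. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
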